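\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ka}{\kappa}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Radial functions and stoquastic adiabatic computation]{Radial Functions, Ground States and the Classical Cost of Stoquastic Adiabatic Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the classical cost of simulating adiabatic quantum computation without a sign problem, up to logarithmic factors in the exponent. For every path of sparse stoquastic Hamiltonians on $n$ qubits with inverse polynomial gap, a randomized classical algorithm samples from the final ground state in time $\exp(O(\sqrt n\log^{3/2}n))$. Hence, the quantum advantage in this model is never exponential in $n$. Conversely, $2^{\Omega(\sqrt n)}$ queries are necessary, which improves the bound $\exp(n^{1/5-o(1)})$ of Gily\'en, Hastings and Vazirani. The algorithm builds a radial test function from local samples. The lower bound rests on weakly spherically symmetric graphs.
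\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much faster than a classical computer a quantum computer can follow the ground state of a slowly changing graph Laplacian with a potential. Such operators are known as \emph{stoquastic} Hamiltonians \cite{BDOT}. They include the Hamiltonians of quantum annealing and of the original adiabatic algorithm \cite{FGGS}. If the graph is sparse, has $2^n$ vertices, and the spectral gap stays above an inverse polynomial in $n$, then a quantum computer needs polynomial time \cite{AT}.

Since the ground states are non-negative, one may hope that a classical Monte Carlo method does equally well. This is true for frustration-free Hamiltonians \cite{BT} and under other additional hypotheses \cite{Br,BG}, but the standard methods fail in general \cite{H13,JJL}; see the survey \cite{AL}. Hastings \cite{H21} proved that every classical algorithm needs a superpolynomial number of queries to the Hamiltonian. Gily\'en, Hastings and Vazirani \cite{GHV} raised this bound to $\exp(n^{1/5-o(1)})$. To our knowledge, no better lower bound and no general algorithm of cost $2^{o(n)}$ were known. In particular, it was open whether the advantage can be exponential in $n$.

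We show that it cannot, and that the correct exponent is $1/2$. The first step is an algorithm. In time $\exp(O(\sqrt n\log^{3/2}n))$, it
\begin{itemize}
\item estimates the entries of any product of polynomially many sparse contractions with non-negative entries, and samples the contributing paths (Theorem~\ref{t:paths} in Section~\ref{s:paths}),
\item samples from the final ground state of any gapped stoquastic adiabatic evolution (Theorem~\ref{t:upper} in Section~\ref{s:upper}).
\end{itemize}
The second step is a family of examples for which
\begin{itemize}
\item every classical algorithm needs $2^{\Omega(\sqrt n)}$ queries (Theorem~\ref{t:lower} in Section~\ref{s:lower}).
\end{itemize}

The second step uses weakly spherically symmetric graphs in the sense of Keller, Lenz and Wojciechowski \cite{KLW}. They observed that the Laplacian reduces to a one-dimensional operator on radial functions as soon as the inner and outer degrees are constant on spheres, no matter how the spheres are wired. They then estimated the bottom of the spectrum of general graphs by transplanting positive radial functions, using only inequalities for these degrees.

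For the lower bound, we use the freedom in the wiring. The quantum evolution sees only the radial operator, while a classical algorithm sees a random tree. The algorithm resembles the comparison run backwards. There is no root, but we construct an analogue of the distance to it: a vertex is moved to the next sphere whenever samples show that its outer degree, weighted by the current radial function, is too large. The spectral bound forces the spheres to shrink so quickly that there are only $O(\sqrt n)$ of them. This number controls the depth of the recursion.

Section~\ref{s:setup} fixes the model. Sections~\ref{s:paths}, \ref{s:upper} and \ref{s:lower} each contain one theorem, a discussion of related work, and the proof. Consequences for quantum annealing and heat kernels are collected in Section~\ref{s:app}.

\section{The set up and basic facts}\label{s:setup}

Let $V=\{0,1\}^n$ and $o=(0,\dots,0)$. Matrices are real and indexed by $V$, and $\|\cdot\|$ denotes both the norm of $\ell^2(V)$ and the operator norm. An integer $\ka\ge n\geq 2$ bounds all size parameters. A matrix is \emph{$\ka$-sparse} if each row and each column has at most $\ka$ non-zero entries. A \emph{query} at $x\in V$ returns the non-zero entries of row $x$ and column $x$, together with their positions.

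Algorithms are classical and randomized. Queries, arithmetic operations and coin tosses have unit cost; see Remark (c) after Theorem~\ref{t:paths} for finite precision. We write
\[
F(n,\ka)=\exp\Big(C\sqrt{n+\log\ka}\,(\log\ka)^{3/2}\Big),
\]
where $C$ is an absolute constant which may change between occurrences. Thus, replacing $\ka$ by a fixed power, or multiplying by such a power, only changes $C$. For $\ka=n^{O(1)}$ we have $F(n,\ka)=\exp(O(\sqrt n\log^{3/2}n))$.

\begin{definition}
A family $H(\tau)$, $0\le\tau\le1$, of symmetric $\ka$-sparse matrices is a \emph{$\ka$-admissible path} if:
\begin{itemize}
\item[(H1)] All off-diagonal entries are non-positive.
\item[(H2)] $\|H(\tau)\|\le1$ and $\|H(\tau)-H(\tau')\|\le|\tau-\tau'|$.
\item[(H3)] The lowest eigenvalue of $H(\tau)$ is simple and has distance at least $1/\ka$ from the rest of the spectrum.
\item[(H4)] The ground state of $H(0)$ is the normalized indicator function of a given subcube $\{0,1\}^k\times\{0\}^{n-k}$, where $0\le k\le n$.
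\end{itemize}
A query specifies both $\tau$ and $x$. The \emph{output distribution} is $\psi(x)^2$, $x\in V$, where $\psi$ is the normalized ground state of $H(1)$.
\end{definition}

Polynomially bounded norms and Lipschitz constants reduce to (H2) by scaling. Condition (H4) covers a basis state and the uniform superposition. By (H1), $H(\tau)$ is the Laplacian of the graph with edge weights $-H(\tau)(x,y)$ plus a potential. By (H3) and the Perron--Frobenius theorem, its ground state can be taken non-negative, and we always do so.

Finally, let $S_r$ be the set of vertices at distance $r$ from a set $S_0$ in a weighted graph. As in \cite{KLW}, but with a set in place of the root, the graph is \emph{weakly spherically symmetric} if the total weights of the edges from $x\in S_r$ to $S_{r+1}$ and to $S_{r-1}$ depend only on $r$. A function is \emph{radial} if it is constant on each sphere. If there are no edges within spheres, the adjacency matrix of such a graph preserves the radial functions and their orthogonal complement.

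\section{Products of non-negative contractions}\label{s:paths}

\subsection{Notations and definitions}

Let $A_1,\dots,A_T$, with $T\le\ka$, be $\ka$-sparse matrices with non-negative entries and $\|A_t\|\le1$. They need not be symmetric. For an interval $I=\{a+1,\dots,a'\}$, an \emph{$I$-path} is a sequence $\om=(x_a,\dots,x_{a'})$ in $V$ whose weight
\[
w(\om)=\prod_{t\in I}A_t(x_{t-1},x_t)
\]
is positive. We regard $\om$ as an edge joining $(x_a,0)$ and $(x_{a'},1)$ in a bipartite multigraph $G_I$ with vertex set $V\times\{0,1\}$. Writing $\om=xy$ for an edge with ends $x$ and $y$, the adjacency operator of $G_I$ is
\[
W\ph(x)=\sum_{\om=xy}w(\om)\ph(y).
\]
Its two off-diagonal blocks are $A_{a+1}\cdots A_{a'}$ and its transpose. Hence,
\begin{equation}\label{e:W}
\|W\|\le1.
\end{equation}
Throughout this section, we set
\[
K=10^4\ka^3,\qquad \Lambda=\log_2K,\qquad d=\big\lceil\sqrt{n/\Lambda}\,\big\rceil+3,\qquad J=6d.
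\]

\begin{definition}
A \emph{scheme} on $G_I$ assigns to each vertex $x$ a probability distribution $P_x$ on the edges at $x$ and a failure symbol $\bot$, as well as a number $p_x(\om)>0$ for each edge $\om$ at $x$. The scheme has \emph{error} $\theta$ if
\[
e^{-\theta}p_x(\om)\le P_x(\om)\le p_x(\om)
\]
for all $x$ and all edges $\om$ at $x$. It has \emph{defect} $j$ if
\[
w(\om)^2\le K^{2j}\,p_x(\om)\,p_y(\om)\qquad\text{for every edge }\om=xy.
\]
\end{definition}

The algorithm will be able to draw from $P_x$ and to evaluate $p_x$.

\begin{example}
If $\ph>0$ satisfies $W\ph\le\ph$, then $P_x(\om)=p_x(\om)=w(\om)\ph(y)/\ph(x)$ defines a scheme with error and defect zero. On a weakly spherically symmetric graph, such supersolutions are found by a one-dimensional recursion \cite[Section~4]{KLW}. We shall use a much coarser radial function which can be computed locally on any graph.
\end{example}

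\subsection{Theorem and remarks}

\begin{theorem}[Sampling of paths]\label{t:paths}
Let $A_1,\dots,A_T$ be as above, let $x,y\in V$ and put $Z=(A_1\cdots A_T)(x,y)$. In time $F(n,\ka)$ one can
\begin{itemize}
\item[(i)] estimate $Z$ with additive error at most $1/\ka$ and failure probability at most $1/\ka$,
\item[(ii)] provided that $Z\ge1/\ka$, sample a path from $x$ to $y$ with a law within total variation distance $1/\ka$ of $w(\om)/Z$.
\end{itemize}
\end{theorem}

\begin{remarks}
(a) Sampling paths from both ends, the inequality defining the defect, and its behavior under products are due to Stahlke \cite{St}. For general sparse matrices, this alone gives a defect which is linear in $T$ and a cost which is exponential in $T$. The new ingredient is Lemma~\ref{l:halving}, which halves the defect.

(b) The construction of the spheres is related to the peeling of sparse graphs in \cite{BE}. Evaluating a procedure with few rounds by local recursion goes back to Parnas and Ron \cite{PR}. Sampling also produces square roots of logarithms in the parallel graph algorithms of \cite{GU,GLM}.

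(c) Rounding the entries down to multiples of $\ka^{-10}$ does not increase the norms. It changes the path weights from $x$ to $y$ by at most $\ka^{-8}$ in total. After rounding, all numbers in the algorithm have $\ka^{O(1)}$ bits. Thus, the time bound also holds for bit operations.
\end{remarks}

\subsection{Proof of Theorem~\ref{t:paths}}

\begin{lemma}[Concatenation]\label{l:concat}
Schemes with error $\theta$ and defect $d$ for two adjacent intervals yield a scheme with error $2\theta$ and defect $2d$ for their union.
\end{lemma}

\begin{proof}
From a left end, draw a path for the first interval and continue from its right end with a path for the second interval. Return $\bot$ if either draw fails. From a right end, proceed in the opposite order. Define $p_x$ as the product of the two corresponding numbers. Then $P$, $p$ and $w$ are all multiplicative, which gives the claim.
\end{proof}

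We now describe one \emph{round} of a procedure which improves a scheme on $G_I$. Along with the scheme, we keep a radius $\rho(x)\in\{0,1,2,\dots\}$ for every vertex, and the radial function
\[
\ph(x)=K^{(d-2)\rho(x)}.
\]
Before the first round, $\rho\equiv0$. An edge $\om=xy$ is \emph{steep at $x$} if
\begin{equation}\label{e:steep}
w(\om)\ph(y)>K^d\,p_x(\om)\ph(x).
\end{equation}
The symbol $\bot$ is not steep. Let $q(x)$ be the $P_x$-probability of the edges which are steep at $x$. The \emph{test} at $x$ takes $K^3$ independent samples from $P_x$ and counts the steep ones. All vertices are then updated simultaneously as follows.
\begin{itemize}
\item If at least $2K$ samples are steep, then $x$ is \emph{moved}. Its radius increases by one, and $P_x$, $p_x$ are unchanged.
\item Otherwise, its radius is unchanged. The new distribution $P'_x$ takes $K$ fresh independent samples from $P_x$. It returns the first steep one if there is any, and the first sample otherwise. We set $p_x'=Kp_x$ on edges which are steep at $x$, and $p_x'=p_x$ on the others.
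\end{itemize}
Call the test \emph{correct} if either $x$ is moved and $q(x)\ge K^{-2}$, or $x$ is not moved and $q(x)\le4K^{-2}$. By the Chernoff bounds, given the state before the round, each test is incorrect with probability at most $e^{-K/3}$.

\begin{lemma}[Number of spheres]\label{l:spheres}
If all tests in $J$ rounds are correct, then afterwards
\[
2\rho(x)\le d+J/2\qquad\text{for all vertices }x.
\]
\end{lemma}

\begin{proof}
Let $\ph$ and $\ph'$ be the radial functions before and after a round. If $x$ is moved, we sum \eqref{e:steep} over the edges which are steep at $x$. The inequality $P_x\le p_x$ is preserved by the rounds, and so
\[
W\ph(x)\ge K^dq(x)\ph(x)\ge K^{d-2}\ph(x)=\ph'(x).
\]
Otherwise, $\ph'(x)=\ph(x)$. By \eqref{e:W},
\[
\|\ph'\|^2\le\|\ph\|^2+\|W\ph\|^2\le2\|\ph\|^2.
\]
Initially, $\|\ph\|^2=2^{n+1}$. Hence, after $J$ rounds, $K^{2(d-2)\rho(x)}\le2^{n+1+J}$, that is,
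\[
2\rho(x)\le\frac{n+1+J}{(d-2)\Lambda}.
\]
The choice of $d$ gives $d(d-2)\Lambda\ge n+1$ and $(d-2)\Lambda\ge2$, which proves the claim.
\end{proof}

\begin{lemma}[Halving the defect]\label{l:halving}
Start from a scheme with error $\theta$ and defect $2d$. If all tests are correct, then $J$ rounds produce a scheme with error $\theta+5J/K$ and defect $d$.
\end{lemma}

\begin{proof}
Suppose that $x$ is not moved in a round, and put $q=q(x)\le4K^{-2}$. Then
\[
P_x'(\om)=
\begin{cases}
P_x(\om)\sum_{i=0}^{K-1}(1-q)^i&\text{if $\om$ is steep at $x$},\\
P_x(\om)(1-q)^{K-1}&\text{otherwise}.
\end{cases}
\]
In both cases, $P_x(\om)/p_x(\om)$ is multiplied by a number between $(1-q)^K\ge e^{-5/K}$ and $1$. This gives the statement about the error.

Call an edge $\om=xy$ \emph{bad} if $w(\om)^2>K^{2d}p_x(\om)p_y(\om)$. A bad edge is steep at one of its ends. Indeed, otherwise we could multiply the two inequalities opposite to \eqref{e:steep} and cancel $\ph(x)\ph(y)$.

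Suppose that $\om$ is bad after $J$ rounds. Since the numbers $p$ never decrease, it was bad throughout. In every round, therefore, one of its ends was moved or the product $p_x(\om)p_y(\om)$ was multiplied by at least $K$. The first alternative occurs at most $\rho(x)+\rho(y)\le d+J/2$ times, by Lemma~\ref{l:spheres}. The second occurs fewer than $2d$ times, since the initial defect is $2d$ and $\om$ is still bad. Hence, $J<3d+J/2$, contradicting $J=6d$.
\end{proof}

We pad the product with identity matrices, so that $T\le2\ka$ is a power of two.

\begin{lemma}[Local evaluation]\label{l:local}
There is a random scheme on $G_{\{1,\dots,T\}}$ which, with probability at least $1-1/(100\ka)$, has defect $d$ and error $1/(30\ka)$. Each draw from $P_x$ and each evaluation of $p_x$ takes time $F(n,\ka)$.
\end{lemma}

\begin{proof}
For an interval of length one, take $P_x(\om)=p_x(\om)=1/\ka$. As $w(\om)\le1$, this scheme has error zero and defect $1\le d$. For each longer dyadic interval, concatenate the schemes of its halves and perform $J$ rounds.

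We have $J\le30\ka$, so the total number of tests is at most $2^{n+1}JT\le120\ka^22^\ka$. All of them are correct with probability at least $1-1/(100\ka)$. In that case, Lemmas~\ref{l:concat} and \ref{l:halving} show that the final scheme has defect $d$ and error at most $5JT/K\le1/(30\ka)$.

It remains to avoid carrying out all the tests. Give each test its own independent random string. Its outcome is a function of that string and of the outcomes of tests from earlier rounds or shorter intervals. We run a test only when its outcome is first needed, and we store the outcome for later use. Draws always use fresh randomness. This produces exactly the same joint law as running all tests in advance.

We measure time in units of $\ka^{O(1)}$ steps. One unit suffices to compute a weight, to consult the stored outcomes, or to do the arithmetic in \eqref{e:steep}. Suppose that, before a round, drawing from $P_x$, evaluating $p_x$ and evaluating $\rho$ each cost at most $E\ge1$ units. Then checking whether an edge is steep costs at most $4E$, and a test costs at most $6K^3E$. After the round, each of the three operations needs one test and at most $K$ draws and checks, so it costs at most $K^4E$. Concatenation multiplies the cost by at most three. The final cost is therefore at most $(3K^{4J})^{\log_2T}$ units. The logarithm of this number is
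\[
O(d\Lambda\log\ka)=O\big((\sqrt{n\Lambda}+\Lambda)\log\ka\big),
\]
which is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:paths}]
Take the scheme of Lemma~\ref{l:local}, and identify $x$ with $(x,0)$ and $y$ with $(y,1)$. Condition on the outcomes of all tests, and assume that they are correct. Put $\theta=1/(30\ka)$.

In one \emph{trial}, we draw from $P_x$ or from $P_y$, each with probability $1/2$. If the result is a path $\om$ from $x$ to $y$, we accept it with probability
\[
\frac{2K^{-d}w(\om)}{p_x(\om)+p_y(\om)}.
\]
This is at most one, since $w(\om)\le K^d\sqrt{p_x(\om)p_y(\om)}$. All other results are rejected. Thus, a trial returns $\om$ with a probability between $e^{-\theta}K^{-d}w(\om)$ and $K^{-d}w(\om)$.

We perform $100\ka^3K^d$ trials, which takes time $F(n,\ka)$. The fraction of accepted trials, multiplied by $K^d$, has mean in $[e^{-\theta}Z,Z]$. As $Z\le1$, its variance is at most $1/(100\ka^3)$. Chebyshev's inequality gives (i).

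If $Z\ge1/\ka$, some trial is accepted with probability at least $1-e^{-50\ka^2}$. The law of the first accepted path is within a factor $e^{\pm\theta}$ of $w/Z$. This gives (ii).
\end{proof}

\section{Simulation of adiabatic evolutions}\label{s:upper}

\subsection{Notations and definitions}

Let $H$ be a $\ka$-admissible path. We set
\[
m=2000\ka^5,\qquad M_i=2-H(i/m),\quad 0\le i\le m.
\]
Each $M_i$ is $(\ka+1)$-sparse, has non-negative entries and has its spectrum in $[1,3]$. Let $\lm_i$ be its largest eigenvalue and $\psi_i\ge0$ the corresponding unit eigenvector. By (H2), $|\lm_i-\lm_{i-1}|\le1/m$. For positive numbers $\mu_i$, to be chosen by the algorithm, let
\[
A_i=M_i/\mu_i,\qquad u_0=\psi_0,\qquad u_i=A_iu_{i-1}.
\]

\subsection{Theorem and remarks}

\begin{theorem}[Classical simulation]\label{t:upper}
For every $\ka$-admissible path, one can sample within total variation distance $1/\ka$ of the output distribution in time $F(n,\ka)$. In particular, for $\ka=n^{O(1)}$ the time is
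\[
\exp\big(O(\sqrt n\log^{3/2}n)\big).
\]
\end{theorem}

\begin{remarks}
(a) The polynomial time simulation of Bravyi and Terhal \cite{BT} uses that ratios of ground state amplitudes of a frustration-free Hamiltonian can be read off from its terms. Bravyi \cite{Br} assumes a guiding state which is correlated pointwise with the ground state. Theorem~\ref{t:upper} needs neither hypothesis, and the ground state energies are not part of the input.

(b) The bound is $2^{o(n)}$ as long as $\log\ka=o(n^{1/3})$. Thus, it remains non-trivial for some superpolynomially small gaps.
\end{remarks}

\subsection{Proof of Theorem~\ref{t:upper}}

The first lemma is a standard estimate for the power method.

\begin{lemma}[Following the ground state]\label{l:follow}
For $1\le i\le m$, the angle between $u_i$ and $\psi_i$ is at most $1/(100\ka)$, and
\begin{equation}\label{e:ratio}
\lm_i-\frac1{2m}\le\mu_i\frac{\|u_i\|}{\|u_{i-1}\|}\le\lm_i.
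\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_i=\angle(u_i,\psi_i)$ and $\beta_i=\angle(u_{i-1},\psi_i)$. Since $\|(M_i-\lm_i)\psi_{i-1}\|\le2/m$, condition (H3) gives $\sin\angle(\psi_{i-1},\psi_i)\le2\ka/m$. Hence,
\[
\beta_i\le\alpha_{i-1}+\pi\ka/m.
\]
All other eigenvalues of $M_i$ lie between $0$ and $(1-\frac1{3\ka})\lm_i$, so $\tan\alpha_i\le(1-\frac1{3\ka})\tan\beta_i$. For $\beta_i\le\pi/4$, concavity of the arctangent yields
\[
\alpha_i\le\beta_i-\frac{\sin\beta_i\cos\beta_i}{3\ka}\le\Big(1-\frac1{6\ka}\Big)\beta_i.
\]
As $\alpha_0=0$, induction gives $\alpha_i\le\beta_i\le6\pi\ka^2/m\le1/(100\ka)$. The middle term of \eqref{e:ratio} lies between $\lm_i\cos\beta_i$ and $\lm_i$. Finally, $\lm_i(1-\cos\beta_i)\le3\beta_i^2/2\le1/(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $U_j$ act on the $j$-th bit by the matrix $2^{-1/2}\left(\begin{smallmatrix}1&0\\1&0\end{smallmatrix}\right)$. This is a $2$-sparse contraction with non-negative entries. By (H4), $u_0=U_k\cdots U_1\delta_o$, where $\delta_o$ is the indicator function of $o$. Therefore, $\|u_i\|^2$ is the $(o,o)$ entry of
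\begin{equation}\label{e:product}
U_1^{\top}\cdots U_k^{\top}\,A_1\cdots A_i\;A_i\cdots A_1\,U_k\cdots U_1.
\end{equation}
Moreover, the paths from $o$ to $o$ with midpoint $y$ have total weight $u_i(y)^2$. We apply Theorem~\ref{t:paths} to these products with $\ka'=10^8\ka m$ in place of $\ka$.

We successively compute numbers $\hat\lm_i$ with $|\hat\lm_i-\lm_i|\le1/m$. One query gives $\hat\lm_0=\lm_0=(M_0u_0)(o)/u_0(o)$. Given $\hat\lm_{i-1}$, set $\mu_i=\hat\lm_{i-1}+2/m$. Then $\lm_i\le\mu_i\le\lm_i+4/m$, so $A_i$ is a contraction. By \eqref{e:ratio}, $\|u_i\|\ge(1-5/m)\|u_{i-1}\|$, and hence
\[
\|u_i\|^2\ge(1-5/m)^{2m}\ge e^{-11}.
\]
Theorem~\ref{t:paths}(i) therefore gives $\|u_i\|^2$ with relative error at most $10^{-3}/m$. Together with the preceding estimate of $\|u_{i-1}\|^2$, this determines the middle term of \eqref{e:ratio} to within $1/(2m)$. We take the result as $\hat\lm_i$. The probability that any of the $m$ estimates fails is at most $m/\ka'$.

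Finally, we sample a path for \eqref{e:product} with $i=m$, using Theorem~\ref{t:paths}(ii), and return its midpoint. Its law is within $1/\ka'$ of $u_m^2/\|u_m\|^2$. The total variation distance between the latter and $\psi_m^2$ is at most the angle between $u_m$ and $\psi_m$, which is at most $1/(100\ka)$. The errors add up to less than $1/\ka$, and the total time is $(m+1)F(n,\ka')=F(n,\ka)$.
\end{proof}

\section{The lower bound}\label{s:lower}

\subsection{Notations and definitions}

For large $n$, let
\[
D=2n^{20},\quad f=n^{-5},\quad h=\Big\lfloor\frac n{100\log_2n}\Big\rfloor,\quad \ell=2h+2,\quad k=\lfloor n/4\rfloor,
\]
and define $\eta$ by $(1-\eta)^h=f$. A \emph{mark} is a random variable which takes the value $i\in\{0,1,2,\dots\}$ with probability $\eta(1-\eta)^i$. Thus, a mark is at least $h$ with probability $f$.

A \emph{tree with timer $0$} is a single vertex. A \emph{tree with timer $t\ge1$} has a root with $D-1$ children. Each child receives an independent mark $\xi$ and is the root of an independent tree with timer $\min\{t-1,\xi\}$. A tree with timer $t$ has at most $D^t$ vertices.

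Take disjoint sets $S_0,\dots,S_\ell$ of size $2^k$, whose elements we call \emph{core} vertices. Join consecutive sets by $D/2$ independent, uniformly random perfect matchings. Whatever the matchings are, this multigraph is weakly spherically symmetric about $S_0$. Keep each edge independently with probability $f$. Join each end of each removed edge to the root of a new independent tree, whose timer is a mark conditioned to be less than $h$.

The resulting graph has at most $(\ell+1)2^k(1+D^h)\le2^{n/2}$ vertices. Label $S_0$ by a random bijection with $\{0,1\}^k\times\{0\}^{n-k}$. Label the other vertices by a random injection into the rest of $V$. Unused labels are isolated vertices. Let $A$ be the adjacency matrix, counting multiplicities, and put
\[
B=\frac{2}{fD}A.
\]
Let $\Pi$ be multiplication by the indicator function of $S_\ell$. Let $Y$ equal $\frac1{2k}\sum_{j\le k}(1+X_j)$ on $\ell^2(S_0)$ and zero on its orthogonal complement, where $X_j$ flips the $j$-th bit. We define $H(\tau)=-M(\tau)/10$ by
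\begin{equation}\label{e:path}
M(\tau)=
\begin{cases}
(1-2\tau)Y+2\tau B&\text{for }\tau\le1/2,\\
B+(4\tau-2)\Pi&\text{for }\tau\ge1/2.
\end{cases}
\end{equation}

\subsection{Theorem and remarks}

\begin{theorem}[Classical lower bound]\label{t:lower}
Let $n$ be sufficiently large. An algorithm which samples within total variation distance $1/10$ of the output distribution of every $n^{21}$-admissible path makes more than $2^{\sqrt n/50}$ queries in the worst case.
\end{theorem}

\begin{remarks}
(a) The overall design is that of \cite{GHV}: a path is thickened into a random graph and hidden by trees which hardly affect the top of the spectrum. Decoration by trees was introduced by Hastings \cite{H21}. Random labels and the reduction to exploring a tree come from Childs et al.\ \cite{CCD}. What is new is the use of timers, so that the depths of nested decorations do not add up, and their analysis in Lemma~\ref{l:timers}.

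(b) The path can be made to start at a basis state, as in \cite{GHV}. One prepends a segment on which the one-bit projections in $Y$ are rotated from the vector $(1,0)$ to $2^{-1/2}(1,1)$, and rescales.
\end{remarks}

\subsection{Proof of Theorem~\ref{t:lower}}

\begin{lemma}[Radial reduction]\label{l:radial}
With probability $1-o(1)$, the path $H$ is $n^{21}$-admissible and its output distribution gives mass at least $1/5$ to $S_\ell$.
\end{lemma}

\begin{proof}
Let $e_r$ be the normalized indicator function of $S_r$, and let
\[
R=\sum_{r=0}^{\ell-1}\big(e_re_{r+1}^\top+e_{r+1}e_r^\top\big).
\]
Group the $j$-th matchings of all pairs of consecutive spheres together. The adjacency matrix of the kept edges is then a sum of $D/2$ independent matrices of norm at most $2$, each with mean $fR$.

We use the matrix Hoeffding inequality \cite[Theorem~1.3]{Tr}: a sum of $j$ independent centered symmetric $N\times N$ matrices of norm at most $a$ has norm at least $t$ with probability at most $2N\exp(-t^2/(8ja^2))$. We take $j=D/2$, $a=4$ and $t=8\sqrt{nD}$. The remaining edges form a forest of degree at most $D$, whose adjacency matrix has norm at most $2\sqrt D$. Hence, with probability $1-o(1)$,
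\begin{equation}\label{e:close}
\|B-R\|\le\frac{20\sqrt{nD}}{fD}\le15n^{-9/2}.
\end{equation}
In this case, sparsity and (H1), (H2), (H4) are immediate.

To verify (H3), first replace $B$ by $R$ in \eqref{e:path}. The span of the $e_r$ and its orthogonal complement are then invariant. On the span, $R$ is the adjacency matrix of a path with $\ell+1$ vertices. On the complement, $R=0$ and $\|Y\|\le1-1/k$. Put $c_j=2\cos(\pi/(j+1))$, the largest eigenvalue of a path with $j$ vertices, and note that $c_{\ell+1}-c_\ell=\Omega(\ell^{-3})$. Let $\lm$ be the largest radial eigenvalue.

Let $\sigma=2\tau\le1$. Then $\lm\ge\max\{1-\sigma,\sigma c_{\ell+1}\}\ge1/2$. Deleting $e_0$ and using interlacing, we see that the second radial eigenvalue is at most $\sigma c_\ell$. The radial gap is thus at least
\[
\max\{1-3\sigma,\ \sigma(c_{\ell+1}-c_\ell)\}=\Omega(\ell^{-3}).
\]
The non-radial eigenvalues are at most $(1-\sigma)(1-1/k)\le\lm-1/(2k)$.

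Now let $\sigma=4\tau-2\in[0,2]$. Deleting $e_\ell$ shows that the radial gap is at least $c_{\ell+1}-c_\ell$. The non-radial eigenvalues are at most $\sigma$. Restricting to the span of $e_{\ell-1}$ and $e_\ell$ gives
\[
\lm\ge\sigma/2+\sqrt{1+\sigma^2/4}\ge\sigma+\sqrt2-1.
\]
So the gap is $\Omega(n^{-3})$ for all $\tau$, and by \eqref{e:close} this remains true with $B$ in place of $R$.

Finally, the ground state $\psi$ of $H(1)$ satisfies
\[
1+\sqrt2-o(1)\le\langle\psi,(B+2\Pi)\psi\rangle\le2+2\|\Pi\psi\|^2+o(1).
\]
Since $(\sqrt2-1)/2>1/5$, the last claim follows.
\end{proof}

Next, consider an infinite rooted tree in which every vertex has $D-1$ children and every non-root vertex $v$ has an independent mark $\xi(v)$. A vertex is \emph{terminal} if, for some $i\ge0$, its ancestor at distance $i$ is a non-root vertex with mark $i$. Here, every vertex is its own ancestor at distance $0$. An \emph{exploration} starts with the root. In each step, it adaptively picks an unexplored child of an explored non-terminal vertex and learns whether this child is terminal.

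\begin{lemma}[Exploring a tree with timers]\label{l:timers}
Let $s=\lceil2/\sqrt\eta\,\rceil$ and assume that $\eta s\le1$. An exploration with at most $q$ steps reaches depth $h$ with probability at most $q\,2^{-\lfloor(h-1)/(2s)\rfloor}$.
\end{lemma}

\begin{proof}
For an explored non-root vertex $v$, let the height $\hgt(v)$ be the largest distance from $v$ to an explored descendant. No child of a terminal vertex is explored, so $\hgt(v)\le\xi(v)$ at all times.

We reveal more than is required: whenever $\hgt(v)$ takes a new value, we disclose whether $\xi(v)$ equals that value. This determines which explored vertices are terminal. Marks are independent and memoryless. Hence, given everything disclosed before a step, the disclosures in that step are independent and each is positive with probability $\eta$.

Let $w_t$ be the vertex picked in step $t$. The non-root ancestors of $w_t$ whose heights take new values are those at distances $0,1,\dots,r_t$, for some $r_t\ge0$. The new height of the ancestor at distance $j$ is $j$. The number $r_t$ is determined before the disclosures of step $t$. Let $N_i$ be the expected number of explored non-root vertices of final height at least $i$. Each such vertex attains height $i$ in exactly one step, so
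\[
N_i=\sum_t\Prob(r_t\ge i),\qquad N_0\le q.
\]

Suppose that $r_t\ge i+s$. With conditional probability $1-(1-\eta)^s\ge\eta s/2$, there is $j\in\{i,\dots,i+s-1\}$ such that the ancestor of $w_t$ at distance $j$ has mark $j$. Then no descendant of that ancestor which is deeper than $w_t$ will ever be explored. Consequently, the ancestor of $w_t$ at distance $i$ has final height exactly $i$, and it attains this height in step $t$. Different steps give different vertices. Therefore,
\[
N_i-N_{i+1}\ge\frac{\eta s}2N_{i+s}.
\]
We sum $s$ consecutive inequalities of this kind and use that $N_i$ is non-increasing. This gives
\[
N_i\ge\frac{\eta s^2}2N_{i+2s}\ge2N_{i+2s}.
\]
If depth $h$ is reached, then a child of the root has height at least $h-1$. The probability of this is at most $N_{h-1}$, and the claim follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Suppose that an algorithm with at most $2^{\sqrt n/50}$ queries exists, and run it on the random path \eqref{e:path}. We let it also query its output, so that it makes $q\le2^{\sqrt n/50}+1$ queries. By Lemma~\ref{l:radial}, it queries a vertex of $S_\ell$ with probability at least $1/10-o(1)$. We show that this probability tends to zero.

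Since $Y$ is known in advance, we may assume that a query at $x$ returns the labels of the neighbors of $x$ in the graph and tells whether $x\in S_\ell$. We generate the graph and the labels as they are needed. When a core vertex is queried, we draw its partners in all matchings in which they are still undetermined, and decide which of these edges are kept. Call a core vertex \emph{touched} once it has been queried or drawn as a partner. At most $q(D+1)$ vertices are ever touched.

A new partner is uniform among the unmatched vertices of a sphere. So it has already been touched with probability $O(qD2^{-k})$. A label in $S_0$ which has not appeared before belongs to a uniformly random vertex of $S_0$ among those whose labels have not appeared. It therefore belongs to a touched vertex with probability $O(qD2^{-k})$. Any other label which has not appeared before is in use with probability $O(2^{-n/2})$. Altogether, one of these three events occurs with probability $O(q^2D^22^{-k})=o(1)$.

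Up to this error, the algorithm explores a random forest with roots in $S_0$, and it can query a non-root vertex only after its parent. In this forest, each new edge at a core vertex independently leads to a new core vertex with probability $f$. Otherwise, it leads to a tree whose timer is a mark conditioned to be less than $h$. To query a vertex of $S_\ell$, the algorithm must query some $z\in S_{h+1}$ and then reach depth $h$ below $z$.

Fix $t\le q$, and condition on the $t$-th query being the first query of such a vertex $z$. The part of the forest below $z$ is independent of the past and of the rest of the forest. Down to depth $h$, it meets neither $S_0$ nor $S_\ell$. Identify its core vertices with the vertices all of whose ancestors below $z$ have marks at least $h$. Such marks create no terminal vertices at depth at most $h$. Thus, until depth $h$ is reached, the answers below $z$ consist of random labels and of the answers in Lemma~\ref{l:timers}, the leaves being the terminal vertices.

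We have $\eta\sim5\ln n/h$, so $\eta s\to0$ and
\[
\frac{h}{2s}\sim\frac{h\sqrt\eta}4\sim\frac14\sqrt{\frac{n\ln2}{20}}>0.046\sqrt n.
\]
By Lemma~\ref{l:timers} and a union bound over $t$, the algorithm queries $S_\ell$ with probability at most $q^2\,2^{-0.045\sqrt n}+o(1)=o(1)$. This is a contradiction.
\end{proof}

\section{Applications to quantum annealing and heat kernels}\label{s:app}

Let $Q_c(n)$ be the least number of queries with which a classical algorithm can sample within total variation distance $1/10$ of the output distribution of every $n^c$-admissible path. Theorems~\ref{t:upper} and \ref{t:lower} combine as follows.

\begin{corollary}[The exponent is one half]
For every integer $c\ge21$,
\[
\Omega(\sqrt n)\le\log Q_c(n)\le O(\sqrt n\log^{3/2}n).
\]
\end{corollary}

We do not determine the correct power of the logarithm. Also, the lower bound concerns Hamiltonians given by queries and says nothing about explicit ones. The upper bound, in contrast, is a bound on time. It applies whenever rows can be computed efficiently, in particular to local Hamiltonians. For instance, scaling and Theorem~\ref{t:upper} give the following statement about the adiabatic algorithm of \cite{FGGS}.

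\begin{corollary}[Quantum annealing]
Let $g:\{0,1\}^n\to\mathbb Q$ be polynomially bounded and computable in polynomial time. Suppose that
\[
-(1-\tau)\sum_{j=1}^nX_j+\tau g
\]
has a simple ground state and a gap of at least $n^{-O(1)}$ for all $\tau\in[0,1]$. Then a classical algorithm finds the minimizer of $g$ with high probability in time $\exp(O(\sqrt n\log^{3/2}n))$.
\end{corollary}

We finally return to the operators of \cite{KLW}. Let $L$ be the Laplacian of a weighted graph on $V$ with counting measure and a non-negative potential. Simulating the killed random walk estimates the heat kernel $e^{-tL}(x,y)$ with a small additive error. This gives no information once $e^{-t\lm_0(L)}$ is smaller than that error, where $\lm_0(L)$ is the bottom of the spectrum. Theorem~\ref{t:paths} gives an estimate at the correct scale.

\begin{corollary}[Heat kernels]
Suppose that $L$ is $\ka$-sparse and $\|L\|\le\ka$. Given $0\le\lm\le\lm_0(L)$, $0\le t\le\ka$ and $x,y\in V$, one can estimate $e^{\lm t}e^{-tL}(x,y)$ in time $F(n,\ka)$, with additive error and failure probability at most $1/\ka$.
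\end{corollary}

\begin{proof}
Let $T=2\ka^2$ and $A=1-t(L-\lm)/T$. Then $A$ has non-negative entries and its spectrum lies in $[0,1]$. Since $|(1-s/T)^T-e^{-s}|\le1/T$ for $0\le s\le T$, the $T$-th power of $A$ is within $1/T$ of $e^{-t(L-\lm)}$ in norm. Apply Theorem~\ref{t:paths}(i) with $T$ in place of $\ka$.
\end{proof}

\end{document}
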